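\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Tm}{T_{\max}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\arsinh}{arsinh}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{On infinite-time singularities of the Willmore flow}
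\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the Willmore flow of a closed surface in $\R^3$ can be smooth for all time and yet become singular.

Our first examples form an open set of spheres of revolution, with energy arbitrarily close to $8\pi$. They lie in the class for which Mayer and Simonett predicted a singularity in finite time and Blatt proved a singularity in finite or infinite time. Each of these flows is immortal and converges to two touching round spheres. Its curvature grows doubly exponentially, with an exponent that we determine.

Our second examples are tori of revolution of turning number zero. They converge to a doubly-covered round sphere of some radius $R$, and their curvature grows like $\exp\bigl((1+o(1))\sqrt{12t}/R^2\bigr)$.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}\label{S:intro}

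Let $f:\Sigma\to\R^3$ be a smooth closed immersed surface, with unit normal $N$, second fundamental form $A$ and mean curvature $H=\operatorname{tr}A$. Its \emph{Willmore energy} is $\W[f]:=\frac14\int_\Sigma H^2$, and the \emph{Willmore flow} is
\begin{equation}\label{E:WF}\tag{WF}
\partial_tf=-\K N,\qquad \K:=\Delta H+|A^\circ|^2H .
\end{equation}
We write $[0,\Tm)$ for the maximal interval of smooth existence, and call the flow \emph{immortal} if $\Tm=\infty$.

Spheres with $\W\le8\pi$ flow to round spheres, by Kuwert and Sch\"atzle \cite{KS01,KS02,KS04}. Tori of revolution with $\W<8\pi$ flow to Clifford tori, by Dall'Acqua, M\"uller, Sch\"atzle and Spener \cite{DMSS24}. Above $8\pi$ singularities appear. Mayer and Simonett \cite{MS02} computed the flow of a sphere of revolution whose profile has a loop, and so total curvature $3\pi$. They saw the loop collapse onto the axis, apparently in finite time. Blatt \cite{Bl09} proved that such spheres do produce singularities, and the same was proved in \cite{DMSS24} for tori whose profile has turning number zero. M\"ader-Baumdicker and Seidel \cite{MBS25} gave examples without symmetry.

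These proofs rest on topological obstructions to convergence. They leave open whether the singularity forms in finite or infinite time, and whether the area stays bounded; see \cite[Section~1.4]{MBS25}. In particular, to our knowledge no closed Willmore flow was known to be both immortal and singular. In this article we show that such flows exist in both classes of surfaces of revolution, and we find their limits and their rates of blowup.

\subsection{On thin necks}

For closed planar curves, McCoy and Wheeler \cite{MW26} write the Euler--Lagrange operator of $\int k_{s^m}^2\,ds$ as the derivative of one complex quantity, and integrate to obtain a gradient inequality. They also use closedness of the curve to control the resonant modes of the linearisation. We adapt both steps to the profile of a surface of revolution. There the complex quantity encodes the translation and dilation conservation laws of the Willmore operator, which are due to Rivi\`ere \cite{Ri08} (see also \cite{Be16}). Their integrated forms were used along the flow by Kuwert and Scheuer \cite{KS21}.

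Consider two nearly round spheres of radii $R_+,R_-\in(\Lambda^{-1},\Lambda)$ that overlap slightly and are joined inside the overlap by a neck of radius $a$. We call such a surface a \emph{spherical $\delta$-chain}, where $\delta$ measures its distance from two touching spheres; Definition~\ref{D:chain} makes this precise. If $\Sigma_+$ is the upper sphere, the force carried by the neck is
\[
F=-\frac1{2\pi}\int_{\Sigma_+}\K\,\ip{N}{e_3}.
\]

\begin{thm}[Gradient inequality]\label{T:GI}
Fix $\Lambda\ge4$. There are $\delta,C>0$ such that every spherical $\delta$-chain satisfies
\[
\Bigl|F\log\frac1a-\frac1{R_+}-\frac1{R_-}\Bigr|\le C\|\K\|_{L^2}
\qquad\text{and}\qquad
\|\K\|_{L^2}\ge\frac1{C\log(1/a)} .
\]
\end{thm}

So the neck can close only when the force vanishes. A force that decays exponentially, but stays positive, gives a neck that shrinks doubly exponentially and never closes.

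\subsection{On immortal flows}

For $R_\pm>0$ let $\lambda_*(R_+,R_-)$ be the unique root in $\bigl(0,24/\max R_\pm^4\bigr)$ of
\begin{equation}\label{E:secular}
\sum_\pm\sum_{l=0}^\infty\frac{(2l+1)R_\pm^2}{(l-1)l(l+1)(l+2)-\lambda R_\pm^4}=0 .
\end{equation}
Numerically, $\lambda_*(R,R)\approx8.7\,R^{-4}$. Our main result is the following.

\begin{thm}[Infinite-time singularities of spheres]\label{T:sphere}
Fix $R^0_+,R^0_->0$ and $\eta>0$. There is a non-empty set of smooth immersed spheres of revolution, $C^4$-open among all spheres of revolution, with the following properties. Each member has $\W<8\pi+\eta$ and a profile of total curvature $3\pi$, and its Willmore flow is immortal. As $t\to\infty$ the flow converges to two externally tangent round spheres of radii $R_\pm$, where $|R_\pm-R^0_\pm|<\eta$. The convergence is uniform after reparametrisation, and smooth away from the point of contact. At that point a catenoidal neck pinches, and
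\[
\lim_{t\to\infty}\frac{\log\log\|A(\cdot,t)\|_\infty}{t}=\lambda_*(R_+,R_-).
\]
\end{thm}

\begin{rem}
Doubly exponential collapse is hard to distinguish numerically from collapse in finite time. We do not claim that the particular surface computed in \cite{MS02} lies in our open set, or that every sphere in Blatt's class is immortal.
\end{rem}

Call a torus of revolution \emph{symmetric} if shifting its profile by half its length acts as a reflection in a horizontal plane. The profile then has turning number zero. For these tori a different mechanism operates, and the rate is different.

\begin{thm}[Infinite-time singularities of tori]\label{T:torus}
Fix $\eta>0$. There is a non-empty set of smooth symmetric tori with $\W<8\pi+\eta$, $C^4$-open among symmetric tori, whose Willmore flows are immortal. Each flow converges to a doubly-covered round sphere of some radius $R\in(0,\infty)$. The convergence is uniform after reparametrisation, and smooth away from the two poles. At each pole a catenoidal neck pinches, and
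\[
\lim_{t\to\infty}\frac{\log\|A(\cdot,t)\|_\infty}{\sqrt t}=\frac{\sqrt{12}}{R^2}.
\]
\end{thm}

Infinite-time singularities are known for the hyperbolic elastic flow of the profile \cite{Sc23}. That flow descends the same energy in another metric, and all its solutions are immortal. A rate of the type in Theorem~\ref{T:torus} occurs for the equivariant harmonic map flow \cite{AH05}, where a maximum principle is available.

For \eqref{E:WF} the main difficulty is to keep the neck open. We show that a positive force makes the second variation coercive, uniformly in the radius of the neck. The standard blowup method of regularity theory then gives a linear equation for the normalised velocity. The conservation laws fix its resonant modes, and its solution shows that the force remains positive.

\subsection{Organisation}

Section~\ref{S:prelim} derives the first integrals and the second variation. Section~\ref{S:GI} analyses the neck and proves Theorem~\ref{T:GI}. Section~\ref{S:coercive} proves the coercivity estimate, and Section~\ref{S:linear} identifies the linear limit. Section~\ref{S:basin} constructs initial data and proves Theorems~\ref{T:sphere} and~\ref{T:torus}.

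\section{Geometric preliminaries and second variation}\label{S:prelim}

All surfaces are obtained by rotating a profile $\gamma=r+iz$, parametrised by arclength $s$, about the $z$-axis. All functions on them are rotationally symmetric. The profile of a sphere has $r>0$ except at its two ends, the \emph{poles}. The profile of a torus is closed and has $r>0$. We write
\begin{gather*}
T=\gamma_s=e^{i\theta},\qquad N=iT,\qquad q=\gamma\cdot T,\qquad h=\gamma\cdot N,\\
k=\theta_s,\qquad p=\frac{\sin\theta}r,\qquad H=k+p,\qquad B=k-p .
\end{gather*}
Set $d\mu:=r\,ds$ and let $\|\cdot\|$ be the norm of $L^2(d\mu)$. Then
\[
|A|^2=\tfrac12(H^2+B^2),\qquad \Delta u=r^{-1}(ru_s)_s,\qquad \K=\Delta H+\tfrac12B^2H .
\]
The normal speed of \eqref{E:WF} is $V:=-\K$. Differentiating $p$ gives the Codazzi equation
\begin{equation}\label{E:codazzi}
(r^2B)_s=r^2H_s .
\end{equation}

\begin{defn}[Currents]
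Set
\[
Z:=re^{i\theta},\qquad \Q:=\bigl(\tfrac12HB+iH_s\bigr)Z,\qquad
\cF:=\Im\Q,\qquad \cD:=\Re(\bar\gamma\Q).
\]
\end{defn}

The quantity $\Q$ plays the part of $\mathcal Q_m$ in \cite[Section~3]{MW26}. The origin may be placed anywhere on the axis. Both $\cF$ and $\cD$ vanish at a pole.

\begin{lem}[First integrals]\label{L:currents}
Every profile satisfies
\begin{gather}
Z_s=1+iHZ,\label{E:Z}\\
\cF_s=r\K\cos\theta,\qquad \cD_s=r\K h,\label{E:currents}\\
r^2\bigl(\tfrac12HB+iH_s\bigr)=(\cD+i\gamma\cF)e^{-i\theta}.\label{E:recover}
\end{gather}
In particular $r^2H_s=\cF q-\cD\sin\theta$.
\end{lem}

\begin{proof}
We have $Z_s=(r^{-1}\cos\theta+ik)Z$ and $1=(r^{-1}\cos\theta-ip)Z$, which give \eqref{E:Z}. Hence
\[
\frac{\Q_s+\frac12HB}{Z}
=\Bigl(\frac{\cos\theta}r-ip\Bigr)(HB+iH_s)+iH\bigl(\tfrac12HB+iH_s\bigr)+\tfrac12(HB)_s+iH_{ss}.
\]
By \eqref{E:codazzi} the real part is $H_s(p-\frac12H+\frac12B)=0$. The imaginary part is $\K$. Thus
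\[
\Q_s=i\K Z-\tfrac12HB .
\]
Since $\Re(\bar\gamma_s\Q)=\frac12rHB$, both identities in \eqref{E:currents} follow. Finally $\cD=r\Re\Q+z\cF$, so $r\Q=\cD+i\gamma\cF$, which is \eqref{E:recover}.
\end{proof}

Let $J:=\Delta+|A|^2$, and define the symmetric form
\begin{equation}\label{E:B}
\begin{gathered}
\cB(u,\varphi):=\int\bigl(Ju\,J\varphi+b(u,\varphi)\bigr)\,d\mu,\\
b(u,\varphi):=-BH_s(u\varphi)_s+\bigl(\tfrac12H^2-BH\bigr)u_s\varphi_s+\tfrac14H^2(B^2-H^2)u\varphi .
\end{gathered}
\end{equation}

\begin{lem}[Second variation]\label{L:second}
Along \eqref{E:WF}, for every smooth $\varphi$,
\begin{equation}\label{E:Vevol}
\frac{d}{dt}\int V\varphi\,d\mu=\int V\partial_t\varphi\,d\mu-\cB(V,\varphi),\qquad
\frac{d}{dt}\|V\|^2=-2\cB(V,V)+\int HV^3\,d\mu .
\end{equation}
If $X=i+\zeta\gamma$ with $\zeta\in\R$, and $\xi=X\cdot N$, then
\begin{equation}\label{E:killing}
J\xi=-\zeta H-(X\cdot T)H_s,\qquad
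\cB(\xi,\varphi)=\int\K\bigl((X\cdot T)\varphi_s-\zeta\varphi\bigr)\,d\mu .
\end{equation}
\end{lem}

\begin{proof}
Under a normal variation with speed $u$ we have
\[
\dot H=Ju,\qquad \dot B=r(u_s/r)_s+HBu,\qquad (ds)^{\cdot}=-ku\,ds,\qquad (d\mu)^{\cdot}=-Hu\,d\mu .
\]
With $\varphi$ held fixed, the variation of $\int\K\varphi\,d\mu=\int(-H_s\varphi_s+\frac12B^2H\varphi)\,d\mu$ is therefore
\[
\int\Bigl(Ju\,\bigl(J\varphi-\tfrac12H^2\varphi\bigr)-BH_su\varphi_s+BH\varphi\,r(u_s/r)_s+\tfrac12B^2H^2u\varphi\Bigr)d\mu .
\]
Integration by parts and \eqref{E:codazzi} give
\begin{align*}
\int BH\varphi\,r(u_s/r)_s\,d\mu&=-\int(HH_s\varphi+BH_s\varphi+BH\varphi_s)u_s\,d\mu,\\
-\tfrac12\int H^2\varphi\,\Delta u\,d\mu&=\int\bigl(HH_s\varphi+\tfrac12H^2\varphi_s\bigr)u_s\,d\mu .
\end{align*}
So the variation equals $\cB(u,\varphi)$. This proves the first identity in \eqref{E:Vevol}. For the second, take $\varphi=V$ and compare with $\frac d{dt}\|V\|^2=\int(2V\partial_tV-HV^3)\,d\mu$.

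The field $X$ generates similarities. Under them $H$ and the measure $\K\,d\mu$ change at the rates $-\zeta H$ and $-\zeta\K\,d\mu$. Subtracting the Lie derivative along the tangential part $(X\cdot T)T$ gives \eqref{E:killing}.
\end{proof}

Smooth closed initial data generate a unique maximal solution of \eqref{E:WF}, which keeps the symmetries of the data. We use two further facts.
\begin{enumerate}
\item[(K1)] If $\Tm<\infty$, then $|A|$ is unbounded on $[0,\Tm)$.
\item[(K2)] If $\Tm=\infty$ and $|A|$ is bounded in a ball of $\R^3$ uniformly in time, then for $t\ge1$ so is each $|\nabla^jA|$ in any smaller concentric ball.
\end{enumerate}
They follow from the lifespan theorem \cite[Theorem~1.2]{KS02} and the interior estimates \cite[Theorem~3.5]{KS01}. Those results assume that $\int|A|^2$ is small in balls of a fixed radius $\varrho$. A bound on $|A|$ provides this, since the area in such a ball is at most $C\varrho^2\W$ by \cite{Si93}.

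\section{A gradient inequality}\label{S:GI}

From now on $\Lambda\ge4$ is fixed and $s_0:=1/(20\Lambda)$. Constants, including those in $O(\cdot)$, depend only on $\Lambda$ unless we say otherwise.

\subsection{The neck}

We say that a profile has a \emph{waist} of radius $a\in(0,1)$ at $s=0$ if $r(0)=a$ and $\theta(0)=-\pi/2$. We measure heights from the waist, so that $\gamma(0)=a$ and $Z(0)=-ia$. Put
\[
\ell:=\log\frac1a,\qquad \nu:=\|\K\|,\qquad \eps:=\nu+\frac1\ell ,
\]
and
\begin{equation}\label{E:FG}
F:=\cF(0)=-H(0)\bigl(1+\tfrac12aH(0)\bigr),\qquad G:=\frac{\cD(0)}a=aH_s(0).
\end{equation}
The catenoid with this waist has $Z=s-ia$. It is described by the functions
\[
\rho:=\sqrt{s^2+a^2},\qquad \sigma:=\arsinh\frac sa,\qquad \tau:=\frac s\rho,\qquad \psi:=\sigma\tau-1,
\]
of which $\tau$ and $\psi$ are its Jacobi fields. They satisfy
\begin{equation}\label{E:jacobi}
\tau_s=\frac{a^2}{\rho^3},\qquad \rho\psi_s=\tau+\frac{a^2\sigma}{\rho^2},\qquad (\rho\psi_s)_s=-\frac{2a^2}{\rho^3}\psi .
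\end{equation}
For $|s|\le s_0$ and small $a$ we have $a|\sigma|\le\rho$, $|\psi_s|\le2/\rho$ and $|\sigma|,|\psi|\le\ell$.

\begin{lem}[Expansion in the neck]\label{L:neck}
Let $\gamma$ be an arc defined for $|s|\le s'\le s_0$, with a waist of sufficiently small radius at $s=0$. Suppose that $|H|\le3\Lambda$ and $\nu\le1$. Then
\begin{gather}
r=\rho+O(\rho^2),\qquad e^{i\theta}=\frac{s-ia}\rho+O(\rho),\qquad B=\frac{2a}{\rho^2}+O(1),\label{E:geom}\\
H_s=F\psi_s+G\tau_s+O\bigl(|F|+\nu+|G|a/\rho\bigr),\label{E:Hs}\\
H=F\psi+G\tau+O\bigl((|F|+\nu)\rho+|G|a|\sigma|\bigr).\label{E:H}
\end{gather}
If $s'=s_0$, then $|F|\ell+|G|\le C$ and
\begin{gather}
H(\pm s_0)=F\ell\pm G+O(\eps),\label{E:ends}\\
H(s_0)+H(-s_0)=(2F-G^2a)\ell+O(|F|+a+\nu).\label{E:fine}
\end{gather}
\end{lem}

\begin{proof}
We have $r\le|\gamma|\le a+|s|\le\sqrt2\rho$. So \eqref{E:Z} gives
\[
|Z-(s-ia)|\le3\sqrt2\Lambda\rho^2\le\rho/2 .
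\]
Since $B=H-2r^{-2}\Im Z$, this proves \eqref{E:geom}. It follows that $z=-a\sigma+O(\rho^2)$ and $q=\rho^2\psi_s+O(\rho^2)$.

By \eqref{E:currents} and the Cauchy--Schwarz inequality, $\cF=F+O(\nu\rho)$ and $\cD=aG+O(\nu\rho^2)$. Lemma~\ref{L:currents} then gives
\begin{equation}\label{E:Hs-exact}
H_s=F\psi_s-aG\,\frac{\sin\theta}{r^2}+O(|F|+\nu),
\end{equation}
and \eqref{E:Hs} follows from \eqref{E:geom}. By \eqref{E:FG}, $H(0)=-F+O(a|F|)$, so integration gives \eqref{E:H}.

Let $s'=s_0$. Then \eqref{E:H} gives $H(\pm s_0)=F\ell\pm G+O(|F|+\nu+|G|a\ell)$. As $H$ is bounded, we may absorb the errors to get $|F|\ell+|G|\le C$, and then \eqref{E:ends}.

We now know that $H=G\sgn s+O(a/\rho+|F|\ell+\rho)$. Inserting this in $\Im Z=-a+\int_0^sH\Re Z$ gives
\[
\frac{\sin\theta}{r^2}=\frac{\Im Z}{r^3}=-\frac a{\rho^3}+\frac{Gs|s|}{2\rho^3}+O\Bigl(\frac a{\rho^2}+\frac{|F|\ell}\rho+1\Bigr).
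\]
Integrate \eqref{E:Hs-exact} from $0$ to $s_0$ and from $0$ to $-s_0$, and add. The even term $a/\rho^3$ drops out, while $\int_0^{\pm s_0}s|s|\rho^{-3}\,ds=\ell+O(1)$ for both signs. Since $a\ell^2\le1$, we obtain \eqref{E:fine}.
\end{proof}

\subsection{Chains}

\begin{defn}[$\delta$-chain]\label{D:chain}
Consider a closed surface of revolution with a marked waist at $s=0$, whose profile consists of the arcs $I_+=[0,\pi R_+]$ and $I_-=[-\pi R_-,0]$. We allow two types.
\begin{itemize}
\item \emph{Spherical}: the far ends of the arcs are poles. We put $H_\pm:=2/R_\pm$.
\item \emph{Toric}: the surface is a symmetric torus and $R_+=R_-=R$. We put $H_\pm:=\pm2/R$.
\end{itemize}
The surface is a \emph{$\delta$-chain} if
\[
\Lambda^{-1}<R_\pm<\Lambda,\qquad |H|<3\Lambda,\qquad \eps+\sum_\pm\int_{I_\pm}|H-H_\pm|\,ds<\delta .
\]
\end{defn}

A toric chain has a second waist at $s=\pi R$, the mirror image of the first. On it the functions $H$, $B$, $V$ and $\cF$ are \emph{antiperiodic}: they change sign under $s\mapsto s+\pi R$. So estimates near the marked waist hold near the second one as well.

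The \emph{necks} of a chain are the points within arclength $s_0$ of a waist, and $\Omega$ denotes their complement. Since $k(0)=a^{-1}+H(0)\ne0$, the waist persists under perturbation. Hence being a $\delta$-chain is a $C^4$-open condition within each type.

\begin{prop}[Structure of chains]\label{P:chain}
There is $\delta_0>0$ such that $\delta_0$-chains have the following properties.
\begin{enumerate}
\item[(i)] Each is a $C\eps$-chain, with $|H|\le2\Lambda+C\eps$ and $a^{-1}\le\|A\|_\infty\le Ca^{-1}$. On $\Omega$ we have $|H-H_\pm|+|H_s|+|B|\le C\eps$.
\item[(ii)] Along a sequence with $\eps\to0$ and convergent radii, the arcs $I_\pm$ converge uniformly to semicircles, and $\W\to8\pi$. The functions $e^{i\theta}$, $H$, $H_s$, $B$ converge uniformly outside any fixed neighbourhood of the waists. The semicircles generate two externally tangent spheres in the spherical case, and one sphere twice in the toric case.
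\item[(iii)] In the spherical case, $F\ell=R_+^{-1}+R_-^{-1}+O(\eps)$ and
\[
\int_{I_\pm}V\cos\theta\,d\mu=\pm F,\qquad \int_{I_\pm}Vh\,d\mu=\pm aG .
\]
\item[(iv)] In the toric case, $F=2aR^{-2}+O(a\eps+\nu/\ell)$. With the origin on the plane of symmetry,
\[
\int_{I_+}V\cos\theta\,d\mu=2F,\qquad \int_{I_+}Vh\,d\mu=0 .
\]
\end{enumerate}
\end{prop}

\begin{proof}
For a constant $c\ne0$, equation \eqref{E:Z} gives
\begin{equation}\label{E:Zcompare}
\Bigl|Z-\frac{e^{ics}-1}{ic}\Bigr|\le a+C\int_{I_\pm}|H-c|\,ds\qquad\text{on }I_\pm .
\end{equation}
With $c=H_\pm$ we find $r=R_\pm|\sin(s/R_\pm)|+O(\delta_0)$. So $r\ge C^{-1}$ at distance at least $s_0$ from the ends of the arcs. There \eqref{E:currents} and \eqref{E:recover} give
\begin{equation}\label{E:bulk}
|H_s|+|HB|\le C(|F|+a+\nu)\le C\eps .
\end{equation}
At distance $d\le s_0$ from a pole, \eqref{E:Z} gives $d/2\le r\le d$. With that pole as origin we have $|\gamma|\le d$, $|\cF|\le C\nu d$ and $|\cD|\le C\nu d^2$. So \eqref{E:bulk} holds on all of $\Omega$.

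By \eqref{E:Hs}, $\int_{-s_0}^{s_0}|sH_s|\,ds\le C\eps$. Together with \eqref{E:bulk} this yields
\[
\int_{I_\pm}|H-H(\pm s_0)|\,ds\le C\eps .
\]
In particular $c:=H(\pm s_0)$ is within $C\delta_0$ of $H_\pm$. At the far end of $I_\pm$ we have $|Z|\le a$, so \eqref{E:Zcompare} gives $|e^{i\pi R_\pm c}-1|\le C\eps$. Hence $c=H_\pm+O(\eps)$. By \eqref{E:ends},
\begin{equation}\label{E:FGvalues}
F\ell=\tfrac12(H_++H_-)+O(\eps),\qquad G=\tfrac12(H_+-H_-)+O(\eps).
\end{equation}
On the necks, \eqref{E:H} now gives $|H|\le|F|\ell+|G|+C\eps\le\max|H_\pm|+C\eps$. The rest of (i) follows from \eqref{E:bulk}, \eqref{E:geom} and $p(0)=-1/a$.

Part (ii) follows from (i), \eqref{E:Hs} and \eqref{E:Zcompare}. Here we use $e^{i\theta}=Z/|Z|$ away from the ends of the arcs, and the bound on $k$ near the poles.

The integral identities in (iii) and (iv) come from integrating \eqref{E:currents}. In the spherical case the currents vanish at the poles. In the toric case $\cF$ is antiperiodic and $\cD$ has period $\pi R$. The formula for $F$ in (iii) is \eqref{E:FGvalues}. In the toric case, antiperiodicity and \eqref{E:bulk} give
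\[
H(s_0)+H(-s_0)=H(s_0)-H(\pi R-s_0)=O(|F|+a+\nu).
\]
So \eqref{E:fine} gives $F=\frac12G^2a+O((a+\nu)/\ell)$, and $G=2/R+O(\eps)$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:GI}]
For small $\delta$, Proposition~\ref{P:chain}(iii) and the Cauchy--Schwarz inequality give
\begin{equation}\label{E:GI}
\frac1{C\ell}\le F\le C\nu .
\end{equation}
Hence $\eps\le C\nu$, and both assertions follow.
\end{proof}

\section{Coercivity of the second variation}\label{S:coercive}

The coefficients of $\cB$ are unbounded as $a\to0$. We first split off the two Jacobi fields of the neck. Then we show that the only large term left has the sign of $F$.

In this section $u$ is a smooth function on a $\delta$-chain, antiperiodic in the toric case, and
\[
\|u\|_J^2:=\|u\|^2+\|Ju\|^2,\qquad \omega:=1+\frac a{\rho^2}.
\]
On the neck, $\omega\rho\le C$ and $\int\omega^2\,d\mu\le C$.

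Let $\xi=\cos\theta+\zeta h$ be as in Lemma~\ref{L:second}. In the spherical case we take $\zeta=0$. In the toric case we take $\zeta=-1/z_c$, where $z_c$ is the height of the plane of symmetry. Then $\xi$ is antiperiodic, and $|\zeta|\le C$ for small $\delta$ by Proposition~\ref{P:chain}(ii). We have $\xi_s=-k\,X\cdot T$, so $\xi(0)=\zeta a$ and $\xi_s(0)=k(0)$.

On the neck, Lemma~\ref{L:neck} gives $|H_s|\le C/\rho$ and $|X\cdot T|\le C\omega\rho$. Thus \eqref{E:killing} gives
\begin{equation}\label{E:xi}
\xi=\tau+O(\rho),\qquad |\xi_s|+|J\xi|\le C\omega .
\end{equation}
On $\Omega$ the functions $\xi$, $\xi_s$, $J\xi$ are bounded. For $|s|\le s_0$ write
\begin{equation}\label{E:split}
u=\alpha\xi+\beta\psi+W,\qquad \alpha:=\frac{u_s(0)}{k(0)},\qquad \beta:=\zeta a\alpha-u(0),
\end{equation}
so that $W(0)=W_s(0)=0$. Put $Y:=|\alpha|+\ell|\beta|$.

\begin{lem}[Splitting in the neck]\label{L:split}
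If $\delta$ is small, then $Y+\|u\|_\infty+\|u_s\|\le C\|u\|_J$, and $|u_s|\le C\|u\|_J$ on $\Omega$. On the neck,
\begin{gather}
\rho^{-1}|W|+|W_s|\le C\|u\|_J,\qquad |u_s|\le C\Bigl(\omega+\frac1{\ell\rho}\Bigr)\|u\|_J,\label{E:W}\\
|u(s)+u(-s)-2\beta\psi(s)|\le C\rho\|u\|_J .\label{E:jump}
\end{gather}
Moreover, for each $\eta>0$ we have $Y\le\eta\|u\|_J+C_\eta\|u\|$ once $\delta\le\delta(\eta)$.
\end{lem}

\begin{proof}
By \eqref{E:geom}, $r^{-1}\cos\theta=s/\rho^2+O(1)$ and $|A|^2=2a^2/\rho^4+O(\omega)$. With \eqref{E:jacobi} this gives $|J\psi|\le C(\rho^{-1}+\ell)$. So on the neck $\|J\psi\|\le C\ell$ and $\|JW\|\le C(\|Ju\|+Y)$.

For $0\le s\le s_0$ let $S(s):=\sup_{[0,s]}|W_s|$, so that $|W|\le\rho S$. Integrating $(rW_s)_s=r(JW-|A|^2W)$ gives
\[
S(s)\le C\|JW\|+C\int_0^s\rho|A|^2S .
\]
Since $\int\rho|A|^2\,ds\le C$, Gronwall's inequality applies. The same argument works for $s\le0$, and so
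\[
\rho^{-1}|W|+|W_s|\le C(\|Ju\|+Y).
\]

Fix a small $s_1$. For $s_1/2\le\pm s\le s_1$ we have $\tau\to\pm1$ and $\psi/\ell\to1$ as $a\to0$. So for small $\delta$, on these intervals,
\[
|\ell\beta\pm\alpha|\le|u|+Cs_1(\|Ju\|+Y).
\]
For one of the two signs the left side equals $Y$. Averaging and absorbing gives $Y\le Cs_1^{-1}\|u\|+Cs_1\|Ju\|$. This proves both bounds for $Y$, and \eqref{E:W} and \eqref{E:jump} follow from \eqref{E:xi}.

On $\Omega$ we have $\|\Delta u\|\le C\|u\|_J$. We bound $u_s$ there by integrating $(ru_s)_s=r\Delta u$, from the poles in the spherical case and from $\pm s_0$ in the toric case. The bounds for $\|u\|_\infty$ and $\|u_s\|$ follow.
\end{proof}

\begin{prop}[Uniform coercivity]\label{P:coercive}
If $\delta$ is small and $F>0$, then
\[
\cB(u,u)\ge\frac12\|Ju\|^2+\frac Fa\beta^2-C\|u\|^2 .
\]
\end{prop}

\begin{proof}
Let $w:=u-\alpha\xi$. By \eqref{E:killing}, \eqref{E:xi} and Lemma~\ref{L:split},
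\[
|\cB(u,u)-\cB(w,w)|=|\alpha\,\cB(\xi,u+w)|\le C\nu\|u\|_J^2,\qquad
\|Jw\|^2\ge\tfrac34\|Ju\|^2-CY^2 .
\]
It remains to bound $\int b(w,w)\,d\mu$ from below. Fix $s_1\le s_0$. For $|s|\le s_1$ we have $w=\beta\psi+W$, and $|B|\le C\omega$, $|H_s|\le C/\rho$, $|H|\le C$.

\smallskip\noindent\emph{The terms containing $W$.} By \eqref{E:W},
\[
r|b(W,W)|\le C\|u\|_J^2,\qquad r|b(\psi,W)|\le C\omega(1+|\sigma|)\|u\|_J .
\]
Now $\int_{-s_1}^{s_1}\omega(1+|\sigma|)\,ds\le C(1+s_1\ell)$ and $|\beta|\le C\|u\|_J/\ell$. So these terms contribute at most $C(s_1+\ell^{-1})\|u\|_J^2$ in absolute value.

\smallskip\noindent\emph{The term quadratic in $\psi$.} Put $H^0:=F\psi+G\tau$. Lemma~\ref{L:neck} gives
\[
rB=\frac{2a}\rho+O(\rho),\qquad H=H^0+O(\rho),\qquad H_s=H^0_s+O(1).
\]
Therefore
\[
r\,b(\psi,\psi)=-\frac{2a}\rho\bigl(2H^0_s\psi\psi_s+H^0\psi_s^2\bigr)+O\Bigl(\frac\ell\rho+\ell^2\omega^2\rho\Bigr).
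\]
The error integrates to $O(\ell^2)$. The terms with the factor $G$ are odd in $s$ and integrate to zero. By \eqref{E:jacobi}, the terms with the factor $F$ form a derivative:
\[
-\frac{6aF}\rho\,\psi\psi_s^2=\frac Fa\bigl((\rho\psi_s)^3\bigr)_s .
\]
At $s=\pm s_1$ we have $\rho\psi_s\to\pm1$ as $a\to0$. Since $F>0$, for small $\delta$ we get
\[
\beta^2\int_{-s_1}^{s_1}b(\psi,\psi)\,d\mu\ge\frac Fa\beta^2-CY^2 .
\]
In the toric case the second neck contributes the same as the first.

\smallskip\noindent\emph{The remaining region.} At distance at least $s_1/2$ from the waists, $|A|$ and $|H_s|$ are bounded in terms of $s_1$. Integrating $w_s^2$ by parts against a cutoff, we bound the rest of $\int|b(w,w)|\,d\mu$ by
\[
C_{s_1}\|w\|\,\|w\|_J\le C_{s_1}(\|u\|+Y)\|u\|_J .
\]

Choose $s_1$ small, then $\eta$ in Lemma~\ref{L:split} small, and then $\delta$ small. Young's inequality finishes the proof.
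\end{proof}

We decrease $\delta_0$ so that Lemma~\ref{L:split} and Proposition~\ref{P:coercive} apply to $\delta_0$-chains. Fix $M\ge1$, to be chosen in Section~\ref{SS:tori}. Call a chain \emph{admissible} if $2/\Lambda\le R_\pm\le\Lambda/2$ and, in the toric case, $\nu\le Ma$.

Along the flow, $\alpha$ and $\beta$ denote the coefficients of $u=V$ in \eqref{E:split}, and $z_0$ is the height of the marked waist in fixed coordinates.

\begin{cor}[Persistence of chains]\label{C:persist}
Fix $t_*>0$. If $\delta$ is small in terms of $\Lambda,M,t_*$, then the flow of an admissible $\delta$-chain is a $C\delta$-chain with $F>0$ for all $t\in[0,t_*]\cap[0,\Tm)$. On this interval
\begin{gather}
\frac d{dt}\nu^2+\frac12\|V\|_J^2+\frac Fa\beta^2\le C\nu^2,\label{E:energy}\\
|R_\pm(t)-R_\pm(0)|+|z_0(t)-z_0(0)|\le C\nu(0),\label{E:drift}
\end{gather}
and in the toric case $|a(t)/a(0)-1|\le C/\ell(0)$. Here $C=C(\Lambda,M,t_*)$.
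\end{cor}

\begin{proof}
Consider the maximal initial subinterval on which the surface is a $\delta_0$-chain with $F>0$ and, in the toric case, $a(0)/2<a<2a(0)$. There \eqref{E:energy} follows from \eqref{E:Vevol}, Proposition~\ref{P:coercive} and $|\int HV^3\,d\mu|\le C\nu^2\|V\|_J$. Hence
\[
\nu(t)+\int_0^t\|V\|_J\,dt'\le C\nu(0).
\]
Since $\partial_t\theta=V_s$, the waist moves along the profile with speed $-\alpha$. So
\begin{equation}\label{E:adot}
\dot z_0=\alpha,\qquad \dot a=V|_{s=0}=\zeta a\alpha-\beta,\qquad
\pi|\dot R_\pm|\le\int|kV|\,ds+2|\alpha| .
\end{equation}
As $\int|k|\,ds\le C$, Lemma~\ref{L:split} gives \eqref{E:drift}. It also gives $|\dot a|\le C\|V\|_J/\ell$, and with $\nu(0)\le Ma(0)$ this is the claim about $a$ in the toric case.

It follows that $\eps(t)\le C\delta$, where in the spherical case we use \eqref{E:GI}. By Proposition~\ref{P:chain} the surface is a $C\delta$-chain with $|H|\le\frac52\Lambda$. Also $F\ell\ge C^{-1}$ in the spherical case, and $F\ge aR^{-2}$ in the toric case because $\nu\le Ca$. So all the conditions defining the subinterval hold with room to spare. Since $a\ge\|A\|_\infty^{-1}$, the waist cannot degenerate before $\Tm$. The subinterval is therefore the whole interval.
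\end{proof}

\section{Linearisation about a chain and the resonant modes}\label{S:linear}

\subsection{The limiting operator}

We use the coordinate $x:=s/R_\pm$ on $I_\pm$. A function of $x\in(-\pi,\pi)$ is then a pair of zonal functions on two copies of the unit sphere, whose Laplacian we call $\Delta_1$. On the limiting spheres, $d\mu$ and $\cB$ become
\[
d\mu_R=R_\pm^2|\sin x|\,dx,\qquad
\cB_R(u,\varphi)=\int R_\pm^{-4}\,\Delta_1u\,(\Delta_1+2)\varphi\,d\mu_R .
\]

In the spherical case let $\cH:=L^2(d\mu_R)$, and let $\cV$ consist of the functions that are $H^2$ on each sphere and satisfy
\begin{equation}\label{E:coupling}
u(0+)+u(0-)=0 .
\end{equation}
This condition says that the two spheres stay in contact. In the toric case let $\cH$ consist of the antiperiodic functions in $L^2(d\mu_R)$, and $\cV$ of those that are $H^2$ on each sphere, with no further condition.

In both cases $\cB_R$ is a closed non-negative form on $\cV$. It defines a self-adjoint operator $\cL$ on $\cH$ with compact resolvent. In the toric case $\ker\cL$ is spanned by $\sgn x$ and $\cos x$, and all other eigenvalues are at least $24R^{-4}$. In the spherical case we need the limit of the force, which is the functional
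\[
\mathsf f(u):=\int_0^\pi u\cos x\,d\mu_R .
\]

\begin{lem}[Spectrum for touching spheres]\label{L:spectrum}
In the spherical case, $\ker\cL$ is spanned by $\sgn x\cos x$ and the restrictions of $1-\cos x$ to $\pm x>0$. The least positive eigenvalue is $\lambda_*=\lambda_*(R_+,R_-)$, and it is simple. It has a unit eigenfunction $\phi_R$ with $\mathsf f(\phi_R)>0$. Both $\lambda_*$ and $\phi_R\in L^\infty$ depend continuously on the radii.
\end{lem}

\begin{proof}
Let $P_l$ be the Legendre polynomials and $b_l^\pm:=R_\pm^{-1}(l+\frac12)^{1/2}$. The functions $e_l^\pm:=b_l^\pm P_l(\cos x)\mathbf 1_{\pm x>0}$ form an orthonormal basis of $\cH$. They diagonalise $\cB_R$, with entries
\[
\lambda_l^\pm:=R_\pm^{-4}(l-1)l(l+1)(l+2).
\]
These vanish only for $l=0,1$, which gives the kernel.

For $u=\sum u_l^\pm e_l^\pm$, condition \eqref{E:coupling} reads $\sum b_l^\pm u_l^\pm=0$. So $\cL u=\lambda u$ means that $(\lambda-\lambda_l^\pm)u_l^\pm=c\,b_l^\pm$ for some multiplier $c$. Hence $\lambda\in(0,\min\lambda_2^\pm)$ is an eigenvalue exactly when $\sum(b_l^\pm)^2/(\lambda_l^\pm-\lambda)=0$, which is \eqref{E:secular}. On this interval the sum increases strictly from $-\infty$ to $+\infty$. So it has a unique root $\lambda_*$, which is continuous in the radii.

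The eigenspace is spanned by the uniformly convergent series $\sum b_l^\pm(\lambda_*-\lambda_l^\pm)^{-1}e_l^\pm$. The coefficient of $e_1^+$ in it is $b_1^+/\lambda_*>0$, and $\mathsf f$ is a positive multiple of $\ip{\cdot}{e_1^+}$.
\end{proof}

\subsection{Convergence of the normalised velocity}

For functions $v_n$ on a sequence of chains, we say that $v_n\to v$ weakly, or strongly, if $v_n(d\mu/dx)^{1/2}\to v(d\mu_R/dx)^{1/2}$ in that sense in $L^2(dx)$.

\begin{prop}[Linearisation]\label{P:linear}
Fix $t_*>0$. Consider the flows of admissible $\delta_n$-chains of one type, where $\delta_n\to0$ and the initial radii tend to $R_\pm$. Let $t_n\le t_*$ be times at which they are smooth, with $t_n\to t_\infty$. Put $v_n:=V/m_n$, where $m_n:=\nu(0)$ in the spherical case and $m_n:=a(0)$ in the toric case. Then along a subsequence $v_n(0)$ converges weakly to some $v_0\in\cH$, and $v(t):=e^{-t\cL}v_0$ has the following properties.
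\begin{enumerate}
\item[(i)] The projection of $v_0$ to $\ker\cL$ is $0$ in the spherical case, and $v_*:=6R^{-4}\cos x$ in the toric case.
\item[(ii)] $v_n(t_n)\to v(t_\infty)$ weakly, and strongly if $t_\infty>0$.
\item[(iii)] $\displaystyle\frac2{m_n}\int_0^{t_n}\ell\beta\,dt\to\int_0^{t_\infty}\bigl(v(0+,t)+v(0-,t)\bigr)\,dt$.
\end{enumerate}
\end{prop}

\begin{proof}
Translate so that $z_0(0)=0$. By Corollary~\ref{C:persist}, the convergence in Proposition~\ref{P:chain}(ii) is uniform in $t\in[0,t_n]$, the waists move by $o(1)$, and
\begin{equation}\label{E:bounds}
\sup_{[0,t_n]}\|v_n\|^2+\int_0^{t_n}\Bigl(\|v_n\|_J^2+\frac{F\beta^2}{a\,m_n^2}\Bigr)dt\le C .
\end{equation}
We construct a limit $v$ and then identify it with $e^{-t\cL}v_0$.

\smallskip\noindent\emph{Compactness.} Let $\chi$ be a smooth function on $\R$ that vanishes near the limiting heights of the waists. Let $\varphi$ equal $\chi(z)$ on one arc and $0$ on the other. On the first arc
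\[
\varphi_s=\chi'\sin\theta,\qquad \Delta\varphi=\chi''\sin^2\theta+\chi'H\cos\theta,\qquad \partial_t\varphi=\chi'V\cos\theta .
\]
So $\varphi$, $\varphi_s$ and $J\varphi$ converge uniformly, and \eqref{E:Vevol} gives
\begin{equation}\label{E:weak}
\frac d{dt}\int v_n\varphi\,d\mu=-\cB(v_n,\varphi)+O(m_n).
\end{equation}
The right side is bounded in $L^2(0,t_n)$. The limits of these $\varphi$ span the smooth zonal functions that vanish near the waists, and these are dense in $L^2(d\mu_R)$. By the Arzel\`a--Ascoli theorem there are a subsequence and a weakly continuous $v:[0,t_\infty]\to\cH$ such that $v_n(t_n')\to v(t')$ weakly whenever $t'_n\le t_n$ and $t_n'\to t'$.

\smallskip\noindent\emph{The resonant modes.} In the spherical case $\cos\theta\to\sgn x\cos x$ and $h\to R_\pm(\cos x-1)$, boundedly and almost everywhere. By \eqref{E:GI}, $a|G|\le Ca\ell\nu=o(m_n)$. So Proposition~\ref{P:chain}(iii) shows that $v(t)\perp\ker\cL$ for every $t$.

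In the toric case $h\to-R$ on $I_+$, with the origin on the plane of symmetry, and $F/m_n\to2R^{-2}$. So Proposition~\ref{P:chain}(iv) gives
\[
\int_0^\pi v\,d\mu_R=0,\qquad \int_0^\pi v\cos x\,d\mu_R=4R^{-2}.
\]
Since $\int_0^\pi\cos^2x\,d\mu_R=\frac23R^2$, the projection of $v(t)$ to the kernel is $v_*$ for every $t$. This proves (i).

\smallskip\noindent\emph{Regularity and contact.} By Fatou's lemma, $P(t):=\liminf\|v_n(t)\|_J$ belongs to $L^2(0,t_\infty)$. Fix $t$ with $P(t)<\infty$, and take a subsequence realising the lower limit. By Lemma~\ref{L:split}, $v_n(t)$ is uniformly bounded and converges to $v(t)$ locally uniformly away from the waists. In particular
\begin{equation}\label{E:liminf}
\liminf\|v_n(t)\|\le\|v(t)\|\qquad\text{for almost every }t .
\end{equation}
The same lemma shows that $v(t)$ is Lipschitz on each sphere, with constant $CP(t)$. Its Laplacian away from the poles has $L^2$ norm at most $CP(t)$, and the Lipschitz bound excludes a point mass at a pole. So $\|v(t)\|_{H^2}\le CP(t)$ on each sphere.

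Apply \eqref{E:jump} to $v_n$, average over $s_1/2\le s\le s_1$, and integrate in time. Letting $n\to\infty$ and then $s_1\to0$ gives (iii), and the same formula on each shorter time interval. In the spherical case $F\ge1/(C\ell)$, so \eqref{E:bounds} gives
\[
\frac1{m_n}\int_0^{t_n}\ell|\beta|\,dt\le C\sup_t(a\ell^3)^{1/2}\to0 .
\]
Thus $v(t)$ satisfies \eqref{E:coupling} for almost every $t$. In both cases we conclude that $v\in L^2(0,t_\infty;\cV)$.

\smallskip\noindent\emph{The equation.} Away from the waists, $\partial_sv_n$ and $Jv_n$ are bounded in $L^2$ of space-time. They converge weakly to the corresponding expressions in $v$, because they do so as distributions. So \eqref{E:weak} passes to the limit:
\[
\frac d{dt}\ip v\varphi=-\cB_R(v,\varphi)
\]
for smooth $\varphi$ vanishing near the waists. The same equation holds for $\varphi\in\ker\cL$, since we have shown that $\ip v\varphi$ is then constant.

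These two classes of test functions span a dense subspace of $\cV$. Indeed, after subtracting an element of the kernel, a function in $\cV$ vanishes at the waists. It is then an $H^2$ limit of smooth zonal functions vanishing there. Such a function vanishes to second order, so cutting it off at distance $d$ changes it by $O(d)$ in $H^2$. We may therefore test with the eigenfunctions of $\cL$, and this gives $v(t)=e^{-t\cL}v_0$.

\smallskip\noindent\emph{Strong convergence.} Let $t_\infty>0$. We may assume from the outset that $\|v_n(t_n)\|$ converges. By \eqref{E:energy} and \eqref{E:liminf}, its limit is at most $e^{C(t_\infty-t)}\|v(t)\|$ for almost every $t<t_\infty$. Letting $t\to t_\infty$ completes the proof of (ii).
\end{proof}

\section{The basins of the singular limits}\label{S:basin}

By Lemma~\ref{L:spectrum} we can fix $\kappa_0\in(0,1)$ and $c_0>0$ such that
\begin{equation}\label{E:cone}
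\kappa_0\,\mathsf f(\phi_R)-\|\mathsf f\|\sqrt{1-\kappa_0^2}\ge c_0
\qquad\text{whenever }\Lambda^{-1}\le R_\pm\le\Lambda .
\end{equation}
On a spherical chain $\nu>0$ by \eqref{E:GI}, and we set
\[
\kappa:=\frac1\nu\int V\phi_R\,d\mu ,
\]
where $\phi_R$ is taken for the radii of the chain. This measures how well the velocity is aligned with the slowest decaying mode.

\subsection{Initial data}

\begin{lem}[Existence of prepared chains]\label{L:data}
There is $M_0<\infty$ such that the following hold for every $\delta>0$.
\begin{enumerate}
\item[(i)] Given $R^0_\pm\in(2/\Lambda,\Lambda/2)$, there is a spherical $\delta$-chain with $|R_\pm-R^0_\pm|<\delta$ and $\kappa>\kappa_0$.
\item[(ii)] There is a toric $\delta$-chain with $|R-1|<\delta$ and $\nu\le M_0a$.
\end{enumerate}
\end{lem}

\begin{proof}
Prescribing $\K$ as a function of $s$ gives an ODE for $(r,z,\theta,H,H_s)$, which is regular while $r>0$. We solve it outwards from a waist of radius $a$, and let $a\to0$.

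We use the following observation twice. Suppose that solutions of $\K=0$ converge smoothly to a compact arc of an open semicircle centred on the axis, and that $|\cF|+|\cD|\le\varrho$ on them. By \eqref{E:recover}, $|B|+|H_s|\le C\varrho$. At a given point, consider the tangent circle centred on the axis. It solves the same ODE, with mean curvature $2p=H-B$. So the two sets of Cauchy data differ by $O(\varrho)$, and the arc is within $O(\varrho)$ of this circle in every $C^j$.

(i) Let $H_\pm$, $\cL$, $\phi_R$ and $\mathsf f$ refer to the radii $R^0_\pm$. By density there is a smooth $g\perp\ker\cL$, compactly supported in $0<|x|<\pi$, with $\ip g{\phi_R}>\kappa_0\|g\|$. By \eqref{E:cone} we may scale it so that $\mathsf f(g)=1$. Solve
\[
\K=-F\,g(s/R^0_\pm),\qquad H(0)=-\frac{H_++H_-}{2\ell},\qquad aH_s(0)=\frac{H_+-H_-}2,
\]
with $F$ given by \eqref{E:FG}. Then $F\ell\pm G\to H_\pm$.

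On any interval $|s|\le s'\le s_0$ where $|H|\le3\Lambda$, estimate \eqref{E:H} improves this bound to $2\Lambda+o(1)$. So the solution exists for $|s|\le s_0$. By Lemma~\ref{L:neck} and \eqref{E:Z}, its Cauchy data at $\pm s_0$ converge to those of the semicircles of radii $R^0_\pm$. It therefore converges smoothly to these semicircles on compact subsets of $0<|x|<\pi$.

Beyond the support of $g$ we have $|\cF|+|\cD|=o(F)$. This follows from \eqref{E:currents}, because $\mathsf f(g)=1$, $g\perp\ker\cL$ and $aG=o(F)$. By the observation we can join each end to a round cap, using a cutoff on a fixed interval, at the cost of $o(F)$ in $\K$. The resulting sphere is an $o(1)$-chain whose radii tend to $R^0_\pm$, and $V/F\to g$ strongly. So $\kappa>\kappa_0$ for small $a$.

(ii) Solve $\K=0$ with $H(0)=-2a$ and $aH_s(0)=2$. Then $F=2a+O(a^3)$, $G=2$, and the currents are constants of size $O(a)$. As in (i), $H\to\pm2$ for $\pm s>0$. Both halves of the solution converge to the unit semicircle above the waist.

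By the observation, for $\pi/4\le\pm s\le3\pi/4$ the solution is within $O(a)$ of a circle centred on the axis, at some height $z_\pm$. By \eqref{E:fine}, $H(s_0)+H(-s_0)=O(a)$. Also $H_s=O(a)$ for $s_0\le|s|\le3\pi/4$, by \eqref{E:recover}. So the radii of the two circles differ by $O(a)$.

Reflect the half $s\le0$ in the plane at height $\frac12(z_++z_-)$. Near the equator its image is within $O(a)$ of the half $s\ge0$, and has the same orientation. Joining the two with a cutoff gives an arc from the waist to its mirror image. This arc and its reflection form the smooth profile of a symmetric torus. The torus is an $o(1)$-chain with $R\to1$ and $\K=O(a)$.
\end{proof}

\subsection{Spheres}

\begin{prop}[Invariant basin for spheres]\label{P:stepS}
There are $\delta_1,c_1>0$ and $\vartheta\in(0,1)$ with the following property. The flow of an admissible spherical $\delta_1$-chain with $\kappa>\kappa_0$ has $\Tm>1$, and
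\[
F(t)\ge c_1\nu(0)\quad(0\le t\le1),\qquad \nu(1)\le\vartheta\,\nu(0),\qquad \kappa(1)>\kappa_0 .
\]
\end{prop}

\begin{proof}
Let $\underline\lambda$ and $\overline\lambda$ be the least and greatest values of $\lambda_*$ for radii in $[\Lambda^{-1},\Lambda]$. Put $c_1:=\frac12c_0e^{-\overline\lambda}$ and $\vartheta:=e^{-\underline\lambda/2}$.

Take any sequence of such flows with $\delta_n\to0$, and any times $t_n\le1$ at which they are smooth. The limit in Proposition~\ref{P:linear} has $\|v_0\|\le1$. It splits as $v_0=y\phi_R+v^\perp$, with $y\ge\kappa_0$ and with $v^\perp$ orthogonal to $\phi_R$ and to $\ker\cL$. If $\lambda'>\lambda_*$ is the next eigenvalue, then
\begin{equation}\label{E:modes}
v(t)=ye^{-\lambda_*t}\phi_R+e^{-t\cL}v^\perp,\qquad
\|e^{-t\cL}v^\perp\|\le e^{-\lambda't}\sqrt{1-y^2}.
\end{equation}
By Proposition~\ref{P:chain}(iii) and \eqref{E:cone},
\[
\frac{F(t_n)}{\nu(0)}\to\mathsf f(v(t_\infty))\ge c_0e^{-\lambda_*t_\infty}\ge2c_1 .
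\]
Arguing by contradiction, we conclude that $F\ge c_1\nu(0)$ on $[0,1]\cap[0,\Tm)$ if $\delta_1$ is small.

Since $F\ell\le C$, this bounds $\ell$ along each such flow, and hence bounds $\|A\|_\infty$. By (K1), $\Tm>1$. We may now take $t_n=1$, where the convergence is strong. By \eqref{E:modes}, $\|v(1)\|\le e^{-\lambda_*}<\vartheta$ and $\ip{v(1)}{\phi_R}>\kappa_0\|v(1)\|$. The other two claims follow, again by contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:sphere}]
Choose $\Lambda$ so that $R^0_\pm\in(2/\Lambda,\Lambda/2)$. For $\delta$ much smaller than $\delta_1$, consider the spherical $\delta$-chains with $|R_\pm-R^0_\pm|<\delta$ and $\kappa>\kappa_0$. They form a $C^4$-open set, which is non-empty by Lemma~\ref{L:data}. For small $\delta$ they have $\W<8\pi+\eta$, by Proposition~\ref{P:chain}(ii). The tangent turns by nearly $\pi$ along each semicircle and, by \eqref{E:geom}, through the neck. The total curvature is a multiple of $\pi$, so it equals $3\pi$.

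We apply Proposition~\ref{P:stepS} repeatedly. After $j$ steps we have $\nu(j)\le\vartheta^j\nu(0)$ and $\kappa(j)>\kappa_0$. By \eqref{E:GI} and Proposition~\ref{P:chain}(i), the surface at time $j$ is a $C\nu(j)$-chain. By \eqref{E:drift}, its radii have changed by at most $C\nu(0)/(1-\vartheta)$. So if $\delta$ is small it is again an admissible $\delta_1$-chain, and the induction continues. The flow is therefore immortal.

By \eqref{E:drift}, the radii and $z_0$ converge, and the limiting radii $R_\pm$ are within $\eta$ of $R^0_\pm$ for small $\delta$. Since $\eps\to0$, Proposition~\ref{P:chain}(ii) and (K2) give the stated convergence. By \eqref{E:geom}, the neck magnified by $1/a$ converges locally in $C^2$ to a catenoid.

It remains to find the rate. Fix an integer $n\ge1$, and apply Proposition~\ref{P:linear} with $t_*=n$ to the flows starting at the times $j\to\infty$. By \eqref{E:modes}, every limit point of $\nu(j+n)/\nu(j)$ lies in $[\kappa_0e^{-\lambda_*n},e^{-\lambda_*n}]$. Since $n$ is arbitrary, $j^{-1}\log\nu(j)\to-\lambda_*$. For $j\le t\le j+1$ we have
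\[
c_1\nu(j)\le F(t)\le C\nu(j),\qquad C^{-1}\le F\ell\le C,\qquad \log\|A\|_\infty=\ell+O(1).
\]
Hence $t^{-1}\log\log\|A\|_\infty\to\lambda_*$.
\end{proof}

\subsection{Tori}\label{SS:tori}

We have $\|v_*\|^2=48R^{-6}$. Fix $M>\max\{M_0,7\Lambda^3\}$, so that $M>\|v_*\|$ for all the radii considered.

\begin{prop}[Invariant basin for tori]\label{P:stepT}
There is $C_1=C_1(\Lambda)$ with the following property. For each $t_*>0$ there is $\delta_2>0$ such that the flow of an admissible toric $\delta_2$-chain has $\Tm>t_*$, and
\[
\nu(t_*)\le Ma(t_*),\qquad
\bigl|\ell(t_*)^2-\ell(0)^2-12R(0)^{-4}t_*\bigr|\le C_1M .
\]
\end{prop}

\begin{proof}
By Corollary~\ref{C:persist}, $a\ge a(0)/2$ on $[0,t_*]\cap[0,\Tm)$. So $\Tm>t_*$ by (K1).

Take a sequence of such flows with $\delta_n\to0$, and apply Proposition~\ref{P:linear} with $t_n=t_*$. We have $\|v_0\|\le M$, and $a(t)/a(0)\to1$ uniformly. Therefore
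\[
\frac{\nu(t_*)^2}{a(t_*)^2}\to\|v(t_*)\|^2\le\|v_*\|^2+e^{-48t_*/R^4}\bigl(M^2-\|v_*\|^2\bigr)<M^2 .
\]

By \eqref{E:adot}, $\frac d{dt}\ell^2=2\ell\beta/a-2\zeta\ell\alpha$. The integral of the last term is $O(a\ell)$ and tends to zero. The integral of $\ell|\beta|/a(0)$ is bounded, by Lemma~\ref{L:split} and \eqref{E:bounds}. So Proposition~\ref{P:linear}(iii) gives
\[
\ell(t_*)^2-\ell(0)^2\to\int_0^{t_*}\bigl(v(0+,t)+v(0-,t)\bigr)\,dt .
\]
The part $v_*$ of $v$ contributes $12R^{-4}t_*$. The remainder is a series in Legendre modes with $l\ge2$. The normalised $l$th mode has supremum $O(l^{1/2})$ and decays at a rate comparable to $l^4$. Hence
\[
\int_0^\infty\|v(t)-v_*\|_\infty\,dt\le C\|v_0-v_*\|\le CM,
\]
with $C$ independent of $t_*$. Both claims now follow by contradiction, with $C_1:=2C+1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:torus}]
Take $\Lambda=4$, and choose $t_*$ with $12\Lambda^{-4}t_*\ge C_1M+1$. For small $\delta$, consider the toric $\delta$-chains with $|R-1|<\delta$ and $\nu<Ma$. They form a $C^4$-open set of symmetric tori with $\W<8\pi+\eta$, which is non-empty by Lemma~\ref{L:data}.

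We apply Proposition~\ref{P:stepT} repeatedly. After $j$ steps,
\[
\ell(jt_*)^2\ge\ell(0)^2+j,\qquad \nu(jt_*)\le Ma(jt_*)\le M\exp\bigl(-\sqrt{\ell(0)^2+j}\,\bigr).
\]
The last expression is summable in $j$, and its sum tends to zero with $\delta$. So by \eqref{E:drift} and Proposition~\ref{P:chain}(i), the surface at time $jt_*$ is again an admissible $\delta_2$-chain. The flow is therefore immortal, its radius tends to a limit $R$, and $\eps\to0$. The convergence statements follow as for spheres.

Fix an integer $n\ge1$. For large $j$, Proposition~\ref{P:stepT} applies from time $jt_*$ with $nt_*$ in place of $t_*$. It gives
\[
\limsup_{j\to\infty}\bigl|\ell((j+n)t_*)^2-\ell(jt_*)^2-12R^{-4}nt_*\bigr|\le C_1M .
\]
Here $n$ is arbitrary, and by Corollary~\ref{C:persist} $\ell$ varies by $o(1)$ during each step. So $\ell(t)^2/t\to12R^{-4}$. Since $\log\|A\|_\infty=\ell+O(1)$, the proof is complete.
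\end{proof}

\end{document}
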